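\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\C{{\mathbb C}} \def\P{{\mathbb P}} \def\V{{\mathbb V}}
\def\M{{\mathcal M}} \def\cC{{\mathcal C}} \def\cF{{\mathcal F}}
\def\cO{{\mathcal O}} \def\cP{{\mathcal P}} \def\cQ{{\mathcal Q}}
\def\g{{\mathfrak g}} \def\h{{\mathfrak h}}
\def\w{\omega} \def\ph{\varphi}

\newcommand\Pic{\operatorname{Pic}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Res{\operatorname{Res}}
\newcommand\divi{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Sharp Franchetta Theorem]{A Sharp Franchetta Theorem for Branched
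Coverings of Moduli Spaces of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

For a subgroup $L$ of finite index in $Sp_g(\Z)$, let $\M_g(L)$ be the moduli
space of genus $g$ curves with a level $L$ structure. In \cite{hain}, Hain
classified the normal functions over $\M_g(L)$ attached to representations of
$Sp_g$ when $g\ge 3$. For the fundamental representation, his theorem says that
every rational section of the universal jacobian is torsion. So the Picard
group of the generic curve has rank one, which is the Franchetta conjecture
with a level. This cannot remain true over all branched coverings of
$\M_g(L)$, as the generic jacobian has infinite rank over an algebraic closure.

In this paper we find the degree at which it first fails. If $g\ge 5$ and the
universal jacobian has a rational section of infinite order over a generically
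finite covering $X\to\M_g(L)$, with arbitrary branching, then
$$
\deg\big(X\to \M_g(L)\big)\ \ge\ g-1.
$$
The bound is attained at every even level, by the covering on which one marks a
point in the divisor of an odd theta characteristic. When $g\ge 8$, every
section that attains it is, up to multiples, a combination of the points of
such a divisor. We prove more: the conjugates of a section of infinite order,
whatever its degree, generate a group of rank at least $g-2$. The bound is
false in genus 4. The precise statements, and a sharp result on zero cycles
that comes from the same argument, are in Section \ref{statements}.

The closest earlier work is Voisin's paper \cite{voisin}, which determines the
sections over all double coverings of $\M_4$. It records the conjecture of
Farkas and Pirola that there are no non-zero ones when $g\ge5$; this is the
case of degree 2 and level 1. Our strategy begins as hers does. We square the
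section to obtain a zero cycle defined over the moduli space, compare its
infinitesimal invariant with that of a tautological cycle, and use an argument
of Ax--Schanuel type. The use of pairs of Schiffer variations to detect zero
cycles is due to Green and Griffiths \cite{gg}. Odd theta characteristics are
also extremal in the work of Fassina and Pirola \cite{fp}, who bound the
support of a divisor, where we bound its field of definition.

Sections \ref{invariants} and \ref{cycles} convert the problem into a quadratic
equation for infinitesimal invariants. Here we need the recent theorem that the
second homology of the Torelli group is algebraic \cite{mp,gaifullin}. Section
\ref{transcendence} shows that these invariants are non-degenerate, and Section
\ref{technical} collects some facts about canonical curves. The bound is proved
in Section \ref{flat}, and the case of equality is settled in Section
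\ref{equality}.

One question is left open. At an odd level, for example over $\M_g$ itself, the
results show that the least degree lies between $g$ and $2g-2$ when $g\ge 8$.
I expect it to be $2g-2$ for large $g$, but I have not been able to prove this.

\section{The Franchetta Conjecture for Branched Coverings}
\label{statements}

Suppose that $g\ge3$. Fix an algebraic closure $k$ of the function field
$\C(\M_g)$, and let $C$ be the generic curve over $k$. Denote the function
field of $\M_g(L)$ by $F_L\subset k$, and the Galois group of $k/F_L$ by $G_L$.
Let $K$ be the canonical bundle of $C$, and let $\kappa$ be its class in
$$
\cP=\Pic C\otimes_\Z\C .
$$
The group $G_L$ acts on $\cP$ with finite orbits. We shall use Hain's theorem
\cite[(8.2), (11.1)]{hain} in the following form.

\begin{theorem}[Hain]\label{hain}
The $G_L$-invariants of $\cP$ are spanned by $\kappa$. The degree of every
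$G_L$-invariant divisor on $C$ is divisible by $g-1$.
\end{theorem}

The effective theta characteristics of $C$ are the odd ones, and each contains
a unique effective divisor $\Theta=x_1+\dots+x_{g-1}$. We shall call $\Theta$
an {\it odd theta divisor}. It is $G_L$-invariant when $L$ is contained in the
level 2 subgroup. Denote the span of the $x_i-x_j$ in $\Pic^0C\otimes\R$ by
$N_\Theta$. The main result is:

\begin{theorem}\label{main}
Suppose that $g\ge5$, that $L$ has finite index in $Sp_g(\Z)$, and that $N$ is
a non-zero $G_L$-stable subspace of $\Pic^0C\otimes\R$. Then
\begin{enumerate}
\item[(a)] $\dim N\ge g-2$;
\item[(b)] each $N_\Theta$ has dimension $g-2$;
\item[(c)] if $g\ge8$ and $\dim N=g-2$, then $N=N_\Theta$ for a
$G_L$-invariant odd theta divisor $\Theta$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Suppose that $g\ge5$ and that $F/F_L$ is an extension of degree $n$. If
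$n<g-1$, the Picard group of the generic curve over $F$ has rank one. If $G_L$
fixes an odd theta divisor, this is false for some $F$ of degree $g-1$. If
$g\ge8$ and $n=g-1$, each $F$-point of $\Jac C$ of infinite order has a
non-zero multiple supported on a $G_L$-invariant odd theta divisor.
\end{corollary}

\begin{proof}
The sum of the conjugates of a point of $\Jac C$ is torsion by (\ref{hain}). So
the conjugates of an $F$-point span a space of dimension at most $n-1$. The
first and last assertions follow. For the second, take $F=F_L(x_1)$. The point
$(g-1)x_1-\Theta$ has infinite order by (b).
\end{proof}

We also obtain the following result on zero cycles. It contains the extension
to $g\ge5$ of Voisin's theorem \cite{voisin} that, in genus 4, a divisor class
of degree zero whose square vanishes is torsion.

\begin{theorem}\label{zero}
Suppose that $g\ge5$ and that $y_1,\dots,y_d\in\Pic^0C\otimes\Q$ are linearly
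independent. If $d\le g-3$, then the cycles
$$
y_i\times y_j+y_j\times y_i\quad (i\le j)\qquad\text{and}\qquad
\kappa\times\kappa-(2g-2)\Delta_\ast\kappa
$$
are linearly independent in $CH^2(C\times C)\otimes\Q$.
\end{theorem}

Here $\Delta$ is the diagonal. This bound is also sharp. The classes
$y_i=x_i-\kappa/(2g-2)$, where $x_i\in\Theta$, span a space of dimension $g-2$,
and $\sum y_i\times y_i$ is a multiple of the last cycle.

\begin{remark}
Part (a) of Theorem \ref{main} is trivially true when $g=3$. It is false when
$g=4$, because of the difference of the two trigonal pencils. Part (c) is false
when $g=6$ and $L=Sp_g(\Z)$. Indeed, the differences of the five tetragonal
pencils span a stable subspace of dimension at most 4. It is not zero, as a
non-zero torsion point has at least $2^{2g}-1$ conjugates. I do not know
whether (c) holds when $g=5$ or 7.
\end{remark}

{}From now on, $g\ge5$.

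\section{Infinitesimal Invariants of Divisors}
\label{invariants}

In this section we put Griffiths' infinitesimal invariant \cite{griffiths} into
a form suited to computation. Set $E=H^0(C,K)$ and $E(-S)=H^0(C,K(-S))$.

The Kodaira--Spencer map identifies the $\C$-derivations of $k$ with
$H^1(C,K^{-1})$. So, for each $p\in C(k)$ with local parameter $z$, there is a
unique $\C$-derivation $v_p$ of $k(C)$ that preserves $k$, is regular away from
$p$, and for which $v_p-z^{-1}\partial/\partial z$ is regular at $p$. This is
the Schiffer variation at $p$. For $\w\in E$ and a point $x\ne p$ with local
parameter $t$, set
$$
\ph^x(p,\w)=-\Res_x\big(\w\, v_p(t)/t\big).
$$

The cotangent space of the universal curve at $x$ is $H^0(K^2(x))$, and the
value of $v_p$ at $x$ is, up to sign, evaluation at $p$. The absolute
differential of $t$ spans the conormal line of the section $x$. So
$\ph^x(p,\w)$ is the value at $p$ of a quadratic differential
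\begin{equation}\label{point}
\ph^x(\w)=\w(x)\,q_x,
\end{equation}
where $q_x\in H^0(K^2(x))$ is conormal to the section $x$.

Extend $\ph$ linearly to divisors. Suppose that $h$ is a non-zero rational
function and $\w_0$ a non-zero rational 1-form. Applying the residue theorem to
$\w\,v_p(h)/h$ and to $\w\,v_p(\w_0)/\w_0$, where $v_p$ acts on forms by Lie
derivative, we obtain
\begin{equation}\label{principal}
\ph^{\divi h}(\w)=\w\,dh/h,\qquad \ph^{\divi\w_0}(\w)=-\w_0\,d(\w/\w_0).
\end{equation}
The first formula shows that $\ph^x(\w)-\w\,dt/t$ is regular at $x$.

For a subspace $W$ of $\cP$, set $W_k=W\otimes_\C k$. A {\it lift} of
$w=\sum n_x x\in\cP_k$ is a map of the form
$$
\ph^w:\w\mapsto\sum n_x\ph^x(\w)+\eta\w,
$$
where $\eta$ is a rational 1-form. By (\ref{principal}), the set of lifts
depends only on $w$. There is a lift that is regular near any given finite set.

If $\w\neq 0$ has divisor $D$, denote the restriction to $D$ of $\ph^w(\w)$,
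for any lift regular near $D$, by
$$
\rho_\w(w)\in H^0(K^2|_D).
$$
It does not depend on the lift. In particular, its value $\ph^w(p,\w)$ at a
zero $p$ of $\w$ depends only on $w$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $\Res_D(\rho_\w(w)/\w)=-\deg w$.
\item[(b)] If $x\in D$, then $\rho_\w(x)$ spans the kernel of
$H^0(K^2|_D)\to H^0(K^2|_{D-x})$.
\item[(c)] The lifts of $\kappa$ are the maps $-\nabla$, where $\nabla$ is a
rational connection on $K$. For each of them, $\dim\nabla E\ge g-1$.
\item[(d)] If $\kappa$ is a linear combination in $\cP$ of $s$ points, then
$s\ge g-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), represent $w$ by a divisor disjoint from $D$ and use the residue
theorem. In (b) we have $\ph^x(\w)=0$. So $\rho_\w(x)$ equals $-\w\,dt/t$ at
$x$ and is zero elsewhere. Part (c) follows from (\ref{principal}), as the
kernel of a connection on a line bundle has dimension at most one. Part (d)
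follows from (c) and (\ref{point}).
\end{proof}

Part (d), for which compare \cite{fp}, shows that the $g-1$ points of an odd
theta divisor are independent in $\cP$. This proves Theorem \ref{main}(b).

\section{Zero Cycles on the Square of the Generic Curve}
\label{cycles}

Each symmetric tensor $Z\in S^2\cP$ can be written as
$\sum_{a=1}^m w_a\otimes w_a$, where the $w_a$ are linearly independent. We
shall call $m$ the {\it rank} of $Z$, and the span $W$ of the $w_a$ its {\it
support}. Denote the vector $(\ph^{w_a}(p,\w))_a\in k^m$ by $\ph(p,\w)$, and
the standard bilinear form on $k^m$ by a dot.

\begin{definition}
The tensor $Z$ is {\it flat} if, for all $p\ne q$ and all
$\w,\beta\in E(-p-q)$,
$$
\ph(p,\w)\cdot\ph(q,\beta)=\ph(q,\w)\cdot\ph(p,\beta).
$$
\end{definition}

The name comes from the flat bilinear forms of Cartan and Moore \cite{moore}.
So does the idea, used in Section \ref{flat}, of studying the kernel attached
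to a general $\w$.

\begin{lemma}\label{test}
If $\sum w_a\times w_a$ and $c\,\kappa\times\kappa+c'\Delta_\ast\kappa$ have
the same class in $H^2(C\times C,\Omega^2_{C\times C/\C})$, where
$c,c'\in\C$, then $Z-c\,\kappa\otimes\kappa$ is flat.
\end{lemma}

\begin{proof}
The derivation $v_p$ acts on $\cO_C\otimes_k\cO_C$ by the Leibniz rule. It thus
gives a rational vector field on $C\times C$, with simple poles along
$p\times C$ and $C\times p$. Since $\w$ and $\beta$ vanish at $p$ and $q$,
contraction with $v_p\wedge v_q$ followed by multiplication by
$\w\boxtimes\beta$ is a regular map $\Omega^2_{C\times C/\C}\to K\boxtimes K$.
It induces
$$
\tau:H^2(\Omega^2_{C\times C/\C})\to H^2(K\boxtimes K)=k .
$$
The class of a point $x$ in $H^1(\Omega^1_{C/\C})$ is represented by the polar
part $dt/t$. So, up to a fixed sign,
$$
\tau(x\times y)=\ph^x(p,\w)\ph^y(q,\beta)-\ph^x(q,\w)\ph^y(p,\beta)
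$$
for points $x,y$ other than $p,q$, and hence for all $x,y\in\cP$. By
(\ref{point}), $\tau(x\times x)=0$ when $x$ is a point. Thus
$\tau(\Delta_\ast\kappa)=0$, and the result follows.
\end{proof}

Let $\cC_g^2$ be the fiber square of the universal curve. Let $\Gamma_g(L)$ be
the level $L$ mapping class group, $T_g$ the Torelli group, and $H$ the
fundamental representation of $Sp_g$. We need three known facts.
\begin{enumerate}
\item[(i)] For $j\le2$, $H^j(T_g,\Q)$ is a finite dimensional algebraic
representation of $Sp_g$. For $j=1$ this is Johnson's theorem (see
\cite{hain}). For $j=2$ it is due to Minahan and Putman \cite{mp} when $g\ge6$,
and to Gaifullin \cite{gaifullin} when $g=5$.
\item[(ii)] If $V$ is an algebraic representation and $i\le2$, then $H^i(L,V)$
is independent of $L$ \cite{borel,tshishiku}.
\item[(iii)] The cohomology class of each codimension 2 cycle on $\cC_g^2$ is
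tautological. When $g=5,6$, the Chow rings of $\M_{g,1}$ and $\M_{g,2}$ are
tautological \cite{cl}. When $g\ge7$, all of $H^4(\cC^2_g,\Q)$ is stable
\cite{boldsen}, and hence tautological \cite{looijenga,mw}.
\end{enumerate}

\begin{proposition}\label{descent}
If $Z\in S^2\cP$ is $G_L$-invariant and its support consists of classes of
degree zero, then $Z-c\,\kappa\otimes\kappa$ is flat for some $c\in\C$.
\end{proposition}

\begin{proof}
We may assume that $L$ is normal and torsion free. By averaging,
$\sum w_a\times w_a$ is represented by a cycle with complex coefficients
defined over $F_L$. Take its closure in the fiber square of the universal curve
over $\M_g(L)$. Apply, on both factors, the relative Chow--K\"unneth projector
onto $H$ defined by $\kappa/(2g-2)$ (see \cite{pty}). This does not change the
generic fiber, as the $w_a$ have degree zero. The class of the resulting cycle
lies in the summand $H^2(\Gamma_g(L),H\otimes H)$.

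By (i), (ii) and the Hochschild--Serre spectral sequence, the finite group
$Sp_g(\Z)/L$ acts trivially on this summand. So the class equals its average.
It therefore comes from a cycle on $\cC_g^2$, and is tautological by (iii).
Over a small enough Zariski open subset of $\M_g(L)$, it is thus a combination
of $\kappa\times\kappa$ and $\Delta_\ast\kappa$.

On a smooth variety, a codimension 2 cycle whose class in $H^4$ vanishes has
trivial class in $H^2(\Omega^2)$, by the degeneration of the logarithmic Hodge
spectral sequence \cite{deligne}. Now apply (\ref{test}).
\end{proof}

\section{A Transcendence Theorem}
\label{transcendence}

Denote the space of lines in $E$ by $\P$, the space of lines in $E(-S)$ by
$\P_S$, and the degree zero part of a subspace $W$ of $\cP$ by $W^0$. The next
result says that the zero locus of $\rho$ has no more than its expected
dimension.

\begin{theorem}\label{expected}
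If $W$ is a finite dimensional subspace of $\cP$, then each component of
$$
\big\{([w],[\w])\in\P(W_k)\times\P:\rho_\w(w)=0\big\}
$$
has dimension at most $\dim W^0-g+1$.
\end{theorem}

\begin{proof}
By (\ref{basic})(a) we may assume that $W=W^0$. Set $d=\dim W$, and suppose
that there is a component of dimension $e>d-g+1$.

Choose divisors $D_1,\dots,D_n$ of degree zero whose classes are independent
and span a space $W'$ containing $W$. Choose a complex variety $B$, \'etale
over $\M_g$, over which the component is defined and over which the supports of
the $D_i$ form a union $\Sigma$ of disjoint sections. The cone over the
component spreads out to a smooth irreducible variety $X$ of triples
$(b,w,\w)$, with $w$ and $\w$ non-zero. It dominates $B$, and
$$
\dim X=3g-1+e>2g+d .
$$
Let $\V$ be the local system of classes in $H^1(C_b-\Sigma_b,\C)$ whose residue
divisor lies in $W\subseteq\bigoplus\C D_i$. Its fiber $V$ is an extension of
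$W$ by $H$, and its monodromy lies in $G=Sp(H)\ltimes\Hom(W,H)$.

We first construct an isotropic map. At a point of $X$, write $w=\sum n_xx$,
where $x\in\Sigma$. Since $\rho_\w(w)=0$, we have
$$
\sum n_x\ph^x(\w)=\eta\w,
$$
where $\eta\in H^0(K(\Sigma))$ has residue divisor $w$. So $\eta$ is an
algebraic section of the flat bundle of $\V$ over $X$. The class of $\w$ in
$H^1(C_b,\Sigma_b)$ gives an algebraic section of its dual. By Griffiths'
formula, $\langle\eta,\nabla^{GM}_v\w\rangle$ is, up to sign, the pairing of
$\eta\w$ with the Kodaira--Spencer class of $v$ in $H^1(K^{-1}(-\Sigma))$. Each
$\ph^x(\w)$ is conormal to the section $x$, so
\begin{equation}\label{contact}
\langle\eta,\nabla^{GM}\w\rangle=0\quad\text{on }X .
\end{equation}

In a local flat frame, $(\eta,\w)$ is therefore a map to $V\times V^\ast$ that
kills the symplectic form. Its rank is at most $2g+d$, so its fibers have
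positive dimension. It is injective on each fiber of $X\to B$. So through a
very general point of $X$ there is an irreducible germ of an analytic curve, not
contracted in $B$, along which $\eta$ and $\w$ are flat. At very general points
of this curve, the Mumford--Tate group of $C_b$ is $GSp(H)$ and the $D_i$ are
independent in $\Jac C_b$.

The rest is the argument of Bl\'azquez-Sanz, Casale, Freitag and Nagloo
\cite{bcfn}. Let $\Omega$ be the connection form on the algebraic principal
$G$-bundle of frames of $\V$ over $X$. It has values in the Lie algebra $\g$ of
$G$, and $d\Omega=-\Omega\wedge\Omega$. Lift the curve to a horizontal curve
$\gamma$ in this bundle, and let $Y$ be the Zariski closure of $\gamma$. The
coordinates $(\sigma_1,\sigma_2)\in V\times V^\ast$ of $(\eta,\w)$ are
algebraic functions on the frame bundle. They are constant on $\gamma$, and so
on $Y$. By (\ref{contact}),
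\begin{equation}\label{hyperplane}
\langle\Omega\sigma_1,\sigma_2\rangle=0\quad\text{on }Y .
\end{equation}

Replace $Y$ by a smooth dense open subset on which $\h_y=\Omega(T_yY)$ has
constant dimension. The Lie derivative of $\Omega|_Y$ along a vector field in
its kernel is zero. So $\h_y$ is constant along $\gamma$, and hence equals a
fixed subspace $\h$ on $Y$. The equation $d\Omega=-\Omega\wedge\Omega$ shows
that $\h$ is a subalgebra. The monodromy of $\V$ over $Y$ lies in the connected
Lie subgroup with Lie algebra $\h$.

This monodromy is Zariski dense in $G$. Indeed, the connected monodromy group
of $H$ over $Y$ is normal in $Sp(H)$ by \cite{andre}. It is non-trivial because
the period map is not constant, so it is $Sp(H)$. The algebraic monodromy group
of the local system attached to $W'$ is defined over $\Q$. It therefore meets
$\Hom(W',H)$ in $\Hom(W'/W'',H)$ for a rational subspace $W''$. The extension
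of local systems given by an integral element of $W''$ splits, as its monodromy
group is $Sp(H)$. By the theorem of the fixed part, that element is torsion in
each $\Jac C_b$ over $Y$. So $W''=0$, which proves the density.

By a theorem of Chevalley, $\h$ has the same derived algebra as its algebraic
hull $\g$. Since $\g$ is perfect, $\h=\g$. This contradicts
(\ref{hyperplane}), as $\langle a(w),\w\rangle\ne0$ for some $a\in\Hom(W,H)$.
\end{proof}

\begin{corollary}\label{inject}
Suppose that $W\subset\cP$ has dimension $m$.
\begin{enumerate}
\item[(a)] If $\dim W^0\le g-2$, then $\rho_\w$ is injective on $W_k$ for every
$\w\ne0$.
\item[(b)] Suppose that $S$ consists of $s\ge1$ points that are independent
modulo $W$. Then the set of $\w\in\P_S$ for which $\rho_\w$ is not injective on
$W_k\oplus k^S$ has dimension at most $m+s-g$. Outside this set,
$W_k\to H^0(K^2|_{D-S})$ is injective.
\end{enumerate}
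\end{corollary}

\begin{proof}
Apply the theorem to $W$ and to $W\oplus\C^S$, and use (\ref{basic})(b).
\end{proof}

Since $\cP$ is infinite dimensional and is spanned by points, the $S$ as in (b)
are Zariski dense in $C^s$. Whenever we choose general points, we take them to
be independent modulo $W$.

\section{Technical Results on Canonical Curves}
\label{technical}

Suppose that $\w\in E$ is general, with divisor $D=p_1+\dots+p_{2g-2}$. The
variety of general $\w$ together with an ordering of its zeros is irreducible
\cite[III.1]{acgh}. So an algebraic condition that holds for one ordered subset
of $D$ holds for all ordered subsets of the same size. We refer to this as {\it
uniform position}. Any $g-1$ of the $p_j$ are general points of $C$.

Choose a parameter $z$ at each $p_j$ with $\w=(z+O(z^2))\,dz$. This identifies
each $H^0(K^n|_D)$ with the algebra $A=k^{2g-2}$. The residue pairing becomes
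$(\xi,\zeta)=\sum\xi_j\zeta_j$. By the residue theorem, the image
$\Lambda\cong E/k\w$ of $E$ in $A$ satisfies $\Lambda^\perp=\Lambda$.

\begin{lemma}\label{quadrics}
Suppose that $R\subset D$ has at least $g-4$ elements, or that $g\ge8$ and $R$
has $g-5$ elements. Let $\Lambda_R$ consist of the elements of $\Lambda$ that
vanish on $R$. Then the multiplication $S^2\Lambda_R\to A$ is injective.
\end{lemma}

\begin{proof}
We may assume that $R$ has $g-1-r$ elements, where $r$ is 3 or 4. Then
$M=K(-R)$ is a general $g^r_{g-1+r}$. The map $S^2H^0(M)\to H^0(M^2)$ has
maximal rank by \cite{jp}. In both cases $\binom{r+2}{2}\le g-1+2r$, so it is
injective.

Suppose that $Q\in S^2H^0(M)$ vanishes on $D-R$. Its image in $H^0(M^2)$ is
then $\w\beta$ for some $\beta\in H^0(M)$. So $Q=\w\beta$ in $S^2H^0(M)$, and
its image in $S^2\Lambda_R$ is zero.
\end{proof}

\begin{lemma}\label{wronskian}
For each invertible $\mu\in A$ and each rational connection $\nabla$ on $K$
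that is regular near $D$, the bilinear form
$$
b(\beta_1,\beta_2)=\sum_j\mu_j^{-1}\beta_1(p_j)\,(\nabla\beta_2)(p_j)
$$
on $E$ is non-zero.
\end{lemma}

\begin{proof}
It suffices to show that the Wronskians
$\beta_1\nabla\beta_2-\beta_2\nabla\beta_1$ span $H^0(K^3|_D)$. They do not
depend on $\nabla$, and the condition is open in $\w$. So we need only check it
for one $\w$.

Let $x$ be a Weierstrass point. As $C$ is general, the orders at $x$ of the
elements of $E$ are $0,1,\dots,g-2,g$. Take $\w$ with divisor $gx+D'$. Curves
with a canonical divisor supported at $n$ points form a family of dimension
$2g-2+n$ \cite{kz}, and this dominates $\M_g$ only if $n\ge g-1$. So $D'$ is
reduced.

The Wronskian of forms of orders $i\ne j$ at $x$ has order $i+j-1$. So all the
orders $0,\dots,g-1$ occur, and the Wronskians span $H^0(K^3|_{gx})$. The
Wronskian of $\w$ and $\beta\in E(-x)$ vanishes on $gx$ and equals
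$-\beta\,d\w$ on $D'$. Finally, $E(-x)\to H^0(K|_{D'})$ is onto, as its kernel
has dimension $h^0((g-1)x)=1$.
\end{proof}

The argument in the next proof is Vermeire's \cite{vermeire}.

\begin{lemma}\label{secant}
Suppose that $g\ge7$ and that $\ell,\ell'\in E^\ast$ are non-zero. If
$Q(\ell,\ell')=0$ for every quadric $Q$ that contains the canonical curve, then
$\ell$ lies in the span of an effective divisor of degree at most 2. The
smallest such divisor is unique.
\end{lemma}

\begin{proof}
The ideal of $C$ is generated by quadrics $Q_a$, and their syzygies are
generated by linear ones \cite{schreyer}. If $\ell$ and $\ell'$ are
proportional, then $\ell\in C$.

Otherwise, for general $s$, the numbers
$c_a=Q_a(\ell+s\ell')=Q_a(\ell-s\ell')$ are not all zero. If $\sum F_aQ_a=0$ is
a linear syzygy, then $\sum c_aF_a$ vanishes at $\ell\pm s\ell'$, and so on the
line through these points. It then vanishes on this line for every syzygy. In
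particular, each $c_aQ_b-c_bQ_a$ vanishes there. So the line meets $C$ in a
divisor of degree 2. Uniqueness holds because $C$ has no $g^1_4$.
\end{proof}

Finally, suppose that $S$ is a set of at most two points. Let
$I_S\subset C\times\P_S$ consist of the $(q,\w)$ with $\w\in E(-S-q)$. It is a
bundle of projective spaces of positive dimension over $C$, and
$\pi:I_S\to\P_S$ is finite and flat. So $\cF_S=\pi_\ast K^2$ is a vector bundle
with fiber $H^0(K^2|_{D-S})$, and
\begin{equation}\label{sections}
H^0(\cF_S)=H^0(C,K^2),\qquad
H^0(\cF_S(j))=H^0\big((\pi_\ast K)(j)\big)=0\quad\text{if }j<0 .
\end{equation}
We omit $S$ when it is empty.

\section{Flat Tensors of Small Rank}
\label{flat}

Throughout this section, $Z$ is a flat tensor of rank $m\ge1$ with support $W$,
and we assume that
\begin{equation}\label{range}
m\le g-2,\qquad\text{or}\qquad m=g-1,\ \kappa\in W\text{ and } g\ge8 .
\end{equation}
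By (\ref{inject})(a), $\rho$ makes $W_k\otimes\cO(-1)$ a subbundle of $\cF$.

Fix a general $\w$, and keep the notation of the previous section. Set
$$
\Pi=\rho_\w(W_k)\subset A,\qquad T=\Pi^\perp .
$$
Then $\dim T=2g-2-m\ge4$. Denote the $j$th coordinate function on $T$ by $e_j$.
By uniform position, any $\dim T$ of the $e_j$ form a basis of $T^\ast$.

Choose lifts of the $w_a$ that are regular near $D$. For $\xi\in A$, set
$\ph(\xi,\beta)=\sum\xi_j\ph(p_j,\beta)$ and $u(\xi)=\ph(\xi,\w)$. The map
$u:A\to k^m$ is onto and has kernel $T$. By flatness, there are unique
$\psi_{ij}\in k$, $i\ne j$, such that
\begin{equation}\label{psi}
\ph(p_i,\w)\cdot\ph(p_j,\beta)-\ph(p_j,\w)\cdot\ph(p_i,\beta)
=\psi_{ij}\beta(p_j)-\psi_{ji}\beta(p_i)
\end{equation}
for all $\beta\in E$. Set $\psi_j(\xi)=\sum_{i\ne j}\xi_i\psi_{ij}$ and
$\psi(\xi)=(\psi_j(\xi))_j\in A$. Then, for all $\xi,\zeta\in A$,
\begin{equation}\label{gauss}
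u(\xi)\cdot\ph(\zeta,\beta)-u(\zeta)\cdot\ph(\xi,\beta)
=\big(\zeta\psi(\xi)-\xi\psi(\zeta),\beta\big).
\end{equation}
The left side vanishes when $\xi,\zeta\in T$. Since $\Lambda^\perp=\Lambda$, we
obtain a map
$$
\alpha:{\textstyle\bigwedge^2}T\to\Lambda,\qquad
\alpha(\xi,\zeta)=\zeta\psi(\xi)-\xi\psi(\zeta).
$$
Its $j$th coordinate is $\alpha_j=\psi_j\wedge e_j$. Adding a vector $\eta$ of
1-forms to the lifts adds $\ph(p_i,\w)\cdot\eta(p_j)$ to $\psi_{ij}$. So
$\alpha$ depends only on $Z$ and $\w$.

\begin{proposition}\label{dichotomy}
If $\alpha\ne0$, there are $f\in T^\ast$, unique up to a scalar, and
$\mu,\mu'\in A$, with $\mu$ invertible, such that
$$
\psi(\xi)=\mu'\xi+f(\xi)\mu\quad\text{for all }\xi\in T.
$$
The image of $\alpha$ is $\mu T'$, where $T'=\ker f$. In particular,
$m\ge g-2$.
\end{proposition}

\begin{proof}
Consider the Pfaffian $\alpha\wedge\alpha:\bigwedge^4T\to S^2\Lambda$. Suppose
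that $R\subset D$ has $2g-6-m$ elements. The space $T_R$ of elements of $T$
that vanish on $R$ has dimension 4, and $\alpha$ takes $\bigwedge^2T_R$ into
$\Lambda_R$. So $\alpha\wedge\alpha$ takes $\bigwedge^4T_R$ into
$S^2\Lambda_R$. Its image in $A$ is zero, since each $\alpha_j$ is
decomposable. By (\ref{quadrics}), $\alpha\wedge\alpha$ vanishes on
$\bigwedge^4T_R$. These lines span $\bigwedge^4T$, so $\alpha\wedge\alpha=0$.

The $\alpha_j$ therefore span a linear space of decomposable 2-forms. Such a
space lies either in $\bigwedge^2U$, where $\dim U=3$, or in $f\wedge T^\ast$
for some $f$. By uniform position, no $\alpha_j$ is zero. Each is divisible by
$e_j$, and the $e_j$ span $T^\ast$. This excludes the first case, and shows
that $f$ is unique up to a scalar.

By uniform position again, $f$ is proportional to no $e_j$. So
$\psi_j=\mu'_je_j+\mu_jf$ on $T$, where $\mu_j\ne0$. Thus
$\alpha(\xi,\zeta)=(f(\xi)\zeta-f(\zeta)\xi)\mu$, which gives the image.
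Finally, $\mu T'\subseteq\Lambda$ implies that $2g-3-m\le g-1$.
\end{proof}

\begin{proposition}\label{nonzero}
If $\alpha\ne0$ and $\kappa\in W$, then $m=g-1$, and there is a connection
$\nabla$ for which the form $b$ of (\ref{wronskian}) vanishes whenever
$\beta_1|_D\in\mu T'$.
\end{proposition}

\begin{proof}
Choose $\zeta\in A$ so that $u(\zeta)$ is the vector of coordinates of $\kappa$
in the basis $w_a$. For $\xi\in T'$, equation (\ref{gauss}) becomes
$$
\big(\xi,\ \ph^\kappa(\beta)+(\zeta\mu'-\psi(\zeta))\beta\big)=0 .
$$
By (\ref{basic})(c), the second entry is $-\nabla\beta|_D$ for some $\nabla$.
This gives the vanishing. Since $b\ne0$, we have $\mu T'\ne\Lambda$, and so
$m>g-2$.
\end{proof}

To treat the case $\alpha=0$, we let $\w$ vary. Fix $p\in C$ and lifts that are
regular near $p$. For $(q,\w)\in I_p$ with $q\ne p$, choose $\beta\in E(-q)$
with $\beta(p)\ne0$, and set
$$
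\Psi_p(q,\w)=
\frac{\ph(q,\w)\cdot\ph(p,\beta)-\ph(p,\w)\cdot\ph(q,\beta)}{\beta(p)} .
$$
By flatness, this does not depend on $\beta$. It is regular for $q\neq p$,
because $\w$ and $\beta$ vanish at $q$. Near $q=p$, let $\beta$ depend
regularly on $q$ and have a simple zero at $q$. Then the numerator vanishes
along $q=p$, and the denominator vanishes there only to first order. So
$\Psi_p$ is regular, also in its dependence on $p$. It is linear in $\w$. Thus
$$
\Psi_p\in H^0(\P_p,\cF_p(1))\otimes K_p,\qquad \Psi_{p_j}(p_i,\w)=\psi_{ij}.
$$

\begin{proposition}\label{vanishing}
If $\alpha=0$, then $W$ contains the class of a point of $C$. If also
$\kappa\in W$, then $m=g-1$.
\end{proposition}

\begin{proof}
The hypothesis says that each $\psi_j$ is a multiple of $e_j$ on $T$. So, for
general $p$, the section $\Psi_p$ lies generically in the image of
$W_k\otimes\cO\to\cF_p(1)$. By (\ref{inject})(b), this map is injective on
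fibers outside a finite subset of $\P_p\cong\P^{g-2}$. The coefficients of
$\Psi_p$ are therefore regular outside a finite set, and so are constant. That
is,
$$
\Psi_p(q,\w)=\ph(q,\w)\cdot\eta(p)
$$
for a unique $\eta(p)$, which depends rationally on $p$.

Subtract $\eta$ from the lifts. We obtain lifts, independent of $\w$, for which
all $\psi_{ij}$ vanish. Since $u$ is onto, (\ref{gauss}) now gives
$\ph(\xi,\beta)=0$ for $\xi\in T$. In other words,
\begin{equation}\label{inside}
\ph^w(\beta)|_D\in\Pi\quad\text{for all $w\in W_k$, all $\beta\in E$, and
general $\w$.}
\end{equation}
If $\kappa\in W$, then $\Pi$ contains the restriction of the fixed space
$\nabla E$. As $D$ contains $g-1$ general points, (\ref{basic})(c) gives
$m\ge g-1$.

Now let $v$ be any non-zero $\ph^w(\beta)$. By (\ref{inside}),
$v|_D=\rho_\w(y(\w))$, where $y$ is a non-zero rational function from $E$ to
$W_k$ that is homogeneous of degree $-1$. It must have a pole along a
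hypersurface. Since $\rho_\w$ is always injective, $y$ is regular wherever $D$
avoids the poles of $v$. So it has a pole, of order $n$ say, along $\P_x$ for
some pole $x$ of $v$.

At a general point of $\P_x$, the vector $\w(x)^ny(\w)$ is defined and
non-zero, and its image in $H^0(K^2|_{D-x})$ vanishes. As
$\dim\P_x>m+1-g$, (\ref{inject})(b) shows that $x\in W$.
\end{proof}

\begin{theorem}\label{rank}
Suppose that $Z$ is any non-zero flat tensor, of rank $m$ and with support $W$.
If $\kappa\in W$, then $m\ge g-1$. If $W=W^0$, then $m\ge g-2$.
\end{theorem}

\begin{proof}
We may assume that $m\le g-2$. The first assertion then follows from
(\ref{nonzero}) and (\ref{vanishing}). If $W=W^0$, then $W$ contains no point.
So $\alpha\ne0$ by (\ref{vanishing}), and (\ref{dichotomy}) applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main}(a) and \ref{zero}]
We may assume that $N$ is finite dimensional. Then $G_L$ acts on it through a
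finite group, and so preserves an inner product. Let $y_1,\dots,y_d$ be an
orthonormal basis. By (\ref{descent}), there is $c\in\C$ for which
\begin{equation}\label{tensor}
Z=\sum y_i\otimes y_i-c\,\kappa\otimes\kappa
\end{equation}
is flat. Its support is $N_\C\oplus\C\kappa$ if $c\ne0$, and $N_\C$ if $c=0$.
In both cases, (\ref{rank}) gives $d\ge g-2$.

Similarly, by (\ref{test}), a non-trivial relation among the cycles of
(\ref{zero}) gives a non-zero flat tensor $Z'-c\,\kappa\otimes\kappa$, where
$Z'$ is supported in the span of the $y_i$. When $d\le g-3$, this contradicts
(\ref{rank}).
\end{proof}

\section{The Case of Equality}
\label{equality}

In this section we prove Theorem \ref{main}(c). Suppose that $g\ge8$ and
$\dim N=g-2$. The tensor $Z$ of (\ref{tensor}) satisfies (\ref{range}). It is
$G_L$-invariant, so every construction that depends only on $Z$ and $\w$ is
$G_L$-equivariant. We show that $\alpha=0$. Otherwise, we will find an
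invariant divisor whose degree is not divisible by $g-1$.

\begin{lemma}
If $c\ne0$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Suppose not. The image of $\alpha$ is then a hyperplane in $\Lambda$, defined
by some $\ell\in E^\ast$. By (\ref{nonzero}) and (\ref{wronskian}),
$b=\ell\otimes\ell'$, where $\ell'\ne0$. The symmetrization of $b$ is
$\sum\mu_j^{-1}\nabla(\beta_1\beta_2)(p_j)$, which depends only on
$\beta_1\beta_2\in H^0(K^2)$. So (\ref{secant}) applies, and attaches to $\w$
an effective divisor of degree 1 or 2.

This divisor depends rationally on $\w$. It is constant, as neither $C$ nor its
symmetric square contains a rational curve. It is therefore $G_L$-invariant,
contrary to (\ref{hain}).
\end{proof}

\begin{lemma}
We have $c\ne0$.
\end{lemma}

\begin{proof}
Suppose that $c=0$, so that $W=W^0$ and $m=g-2$. By (\ref{vanishing}),
$\alpha\ne0$. Comparing dimensions in (\ref{dichotomy}), we see that
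$T'=\mu^{-1}\Lambda$. Regard $f$ as an element of $T^\ast=A/\Pi$. Taking
orthogonal complements gives
\begin{equation}\label{span}
\mu\Lambda=\Pi+kf .
\end{equation}

Let $\cQ$ be the vector bundle $\cF/(W_k\otimes\cO(-1))$ on $\P$. By
(\ref{basic})(a), $q\mapsto\Res_D(q/\w)$ defines a map $\Res:\cQ(1)\to\cO$. On
$\P_p$, the section $\delta_p=-\rho_\w(p)$ of $\cF(1)$ has residue 1 and spans
the kernel of $\cF(1)\to\cF_p(1)$. So $\Psi_p$ has a unique lift to $\cF(1)$
with residue zero. Denote its image in $\cQ(1)$ by $a_p$. It does not depend on
the lifts of the $w_a$. The $a_p$ therefore form a global section $a$ of
$\pi_\ast K\otimes\cQ(1)$ over $\P$. At a general $\w$ we have
$\delta_{p_j}=e_j$, and so by (\ref{dichotomy})
\begin{equation}\label{a}
a_{p_j}=\mu_j\big(f-(\Res f)\,\delta_{p_j}\big).
\end{equation}

{\it Step 1: $\Res f\ne0$.} Otherwise $a=\mu\otimes f$ has rank one. Rescale
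$\mu$ and $f$ to be global sections of $(\pi_\ast K)(i)$ and $\cQ(j)$ that do
not vanish on any hypersurface. Since $a$ is regular, $i+j\le1$. Line bundles
on $\P$ have no $H^1$, so $f$ lifts to a section $\tilde f$ of $\cF(j)$. By
(\ref{sections}), $i,j\ge0$, and so $i\le1$. By (\ref{span}), for each
$\beta\in E$,
$$
\mu\beta=\rho_\w(y(\beta))+y_0(\beta)\tilde f,
$$
where $y(\beta)$ and $y_0(\beta)$ are polynomials in $\w$ of degrees $i-1$ and
$i-j$. So $y$ is a constant linear map $E\to W_k$. Its kernel contains two
independent forms $\beta_1,\beta_2$. Then $\beta_1/\beta_2$ is constant on a
general canonical divisor, which is absurd.

Normalize $f$ so that $\Res f=1$. Then (\ref{a}) reads
$$
a_p=\mu(p,\w)(f-\delta_p),
$$
where $\mu(p,\w)$ is a rational section of $K$ on $I$.

{\it Step 2: $\mu(p,\w)$ is independent of $\w$.} Let $S=\{p,p'\}$ be general.
For general $\w\in\P_S$, the vectors $f,\delta_p,\delta_{p'}$ of $T^\ast$ are
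independent. For otherwise, by uniform position, $f$ would lie in the span of
every pair of the $e_j$, and would vanish.

By (\ref{inject})(b), $\delta_p$ and $\delta_{p'}$ are independent in $\cQ$ on
the complement $U$ of a finite subset of $\P_S\cong\P^{g-3}$. The quotient
$\cQ_S=\cF_S/(W_k\otimes\cO(-1))$ is a vector bundle on $U$. The images of
$a_p$ and $a_{p'}$ in it are non-zero and generically proportional. So they are
$\ell s$ and $\ell's$, where $s\in H^0(U,\cQ_S(j))$ and $\ell,\ell'$ are forms
of degree $1-j$. Line bundles on $U$ have no $H^1$, so $s$ lifts to a section
of $\cF_S(j)$, which extends over $\P_S$. By (\ref{sections}), $j$ is 0 or 1.

Suppose that $j=0$. Then $s\in H^0(C,K^2)$, and $s$ has residue zero. So we
have the equations
$$
a_p=\ell s+r(\delta_p-\delta_{p'}),\qquad
a_{p'}=\ell's+r'(\delta_p-\delta_{p'})
$$
in $\cQ(1)$ over $\P_S$. Here $r$ and $r'$ are regular on $U$, and hence
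constant. They are not both zero, as $a_p$ and $a_{p'}$ are independent. After
interchanging $p$ and $p'$ if necessary, we have $r\ne0$. A third general point
$p''$ gives, in the same way, $a_p=\ell''s''+r''(\delta_p-\delta_{p''})$. So
$$
r(\delta_p-\delta_{p'})=r''(\delta_p-\delta_{p''})\quad\text{in }\cQ
$$
on the subspace $\ell=\ell''=0$ of $\P_{\{p,p',p''\}}$. This subspace has
dimension at least $g-6\ge2$. But by (\ref{inject})(b), such a relation can
hold only in dimension at most 1.

Thus $j=1$, and $\ell,\ell'$ are non-zero constants. It follows that
$a_p-(\ell/\ell')a_{p'}=r(\delta_p-\delta_{p'})$, where $r$ is again constant.
Comparing coefficients of $\delta_p$ gives $\mu(p,\w)=-r$ on $\P_S$. A general
point of $\P_p$ lies on several of the hyperplanes $\P_S$, and their tangent
spaces span. So $\mu(p,\w)$ is constant on $\P_p$.

{\it Step 3.} We have shown that $\mu$ is a rational 1-form on $C$. Let
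$U'\subset\P$ be the complement of the hyperplanes $\P_x$, where $x$ runs
through its zeros and poles. On $U'$, the section $f=\delta_p+a_p/\mu(p)$ of
$\cQ(1)$ is regular. It has no zeros there, as its residue is 1.

The spaces $\Lambda$ form the bundle $(E\otimes\cO)/\cO(-1)$, whose determinant
is $\cO(1)$. Over $U'$, multiplication by $\mu$ makes this a subbundle of
$\cF$. By (\ref{span}), it is there an extension of $f\cdot\cO(-1)$ by
$W_k\otimes\cO(-1)$. Taking determinants, we obtain an isomorphism
$\cO(1-g)\cong\cO(1)$ over $U'$, well defined up to a scalar.

This is a rational section of $\cO(g)$. Its divisor has the form
$\sum n_x\P_x$, where $\sum n_x=g$. So $\sum n_xx$ is a $G_L$-invariant divisor
of degree $g$ on $C$, contrary to (\ref{hain}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
By the two lemmas and (\ref{vanishing}), the space $W=N_\C\oplus\C\kappa$
contains a point. It then contains the $G_L$-orbit $O$ of that point. By
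(\ref{hain}), the sum of the points of $O$ is a non-zero multiple of $\kappa$.
So, by (\ref{basic})(d), $O$ contains a basis $x_1,\dots,x_{g-1}$ of $W$.
Writing $\kappa$ in this basis, we obtain a connection $\nabla$ with
$$
\nabla E\subseteq\langle q_{x_1},\dots,q_{x_{g-1}}\rangle .
$$

Suppose that $O$ contains another point $x$, and write $x=\sum n_ix_i$ in
$\cP$. Then $\ph^x(\beta)-\sum n_i\ph^{x_i}(\beta)=\eta\beta$ for all
$\beta\in E$, where the 1-form $\eta$ has a pole at $x$. Counting dimensions,
we see that $\eta E$ is the span of $q_x$ and the $q_{x_i}$. So
$\nabla E\subseteq\eta E$. Since $\Lambda$ is isotropic, the form $b$ attached
to $\nabla$ and $\mu=\eta|_D$ vanishes, contrary to (\ref{wronskian}).

Thus $\Theta=x_1+\dots+x_{g-1}$ is $G_L$-invariant, $\kappa=2\Theta$ in $\cP$,
and $\nabla=-2\sum\ph^{x_i}$. This connection is regular away from $\Theta$,
and near each $x_i$ it differs from $d-2\,dt/t$ by a regular form. Since
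$\dim\nabla E<g$, it has a non-zero horizontal section in $E$. The divisor of
that section is $2\Theta$. So $\Theta$ is an odd theta divisor, and
$N=N_\Theta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{andre} Y.~Andr\'e, {\it Mumford--Tate groups of mixed Hodge structures
and the theorem of the fixed part}, Compositio Math.\ 82 (1992).

\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris, {\it
Geometry of Algebraic Curves I}, Springer, 1985.

\bibitem{bcfn} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, {\it A
differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{boldsen} S.~Boldsen, {\it Improved homological stability for the
mapping class group with integral or twisted coefficients}, Math.\ Z.\ 270
(2012).

\bibitem{borel} A.~Borel, {\it Stable real cohomology of arithmetic groups II},
in Manifolds and Lie Groups, Birkh\"auser, 1981.

\bibitem{cl} S.~Canning, H.~Larson, {\it On the Chow and cohomology rings of
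moduli spaces of stable curves}, arXiv:2208.02357.

\bibitem{deligne} P.~Deligne, {\it Th\'eorie de Hodge II}, Publ.\ Math.\ IHES
40 (1971).

\bibitem{fp} L.~Fassina, G.~P.~Pirola, {\it A few remarks on sections of the
Picard bundle of family of curves}, arXiv:2602.14888.

\bibitem{gaifullin} A.~Gaifullin, {\it Finite generation, algebraicity, and
representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem{gg} M.~Green, P.~Griffiths, {\it An interesting 0-cycle}, Duke Math.\
J.\ 119 (2003).

\bibitem{griffiths} P.~Griffiths, {\it Infinitesimal variations of Hodge
structure III}, Compositio Math.\ 50 (1983).

\bibitem{hain} R.~Hain, {\it Torelli groups and geometry of moduli spaces of
curves}, arXiv:alg-geom/9403015.

\bibitem{jp} D.~Jensen, S.~Payne, {\it Tropical independence II: the maximal
rank conjecture for quadrics}, Algebra Number Theory 10 (2016).

\bibitem{kz} M.~Kontsevich, A.~Zorich, {\it Connected components of the moduli
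spaces of Abelian differentials with prescribed singularities}, Invent.\ Math.\
153 (2003).

\bibitem{looijenga} E.~Looijenga, {\it Stable cohomology of the mapping class
group with symplectic coefficients and of the universal Abel--Jacobi map},
J.~Algebraic Geom.\ 5 (1996).

\bibitem{mw} I.~Madsen, M.~Weiss, {\it The stable moduli space of Riemann
surfaces: Mumford's conjecture}, Ann.\ of Math.\ 165 (2007).

\bibitem{mp} D.~Minahan, A.~Putman, {\it The second rational homology of the
Torelli group}, preprint, 2025.

\bibitem{moore} J.~D.~Moore, {\it Submanifolds of constant positive curvature
I}, Duke Math.\ J.\ 44 (1977).

\bibitem{pty} D.~Petersen, M.~Tavakol, Q.~Yin, {\it Tautological classes with
twisted coefficients}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 54 (2021).

\bibitem{schreyer} F.-O.~Schreyer, {\it A standard basis approach to syzygies
of canonical curves}, J.~Reine Angew.\ Math.\ 421 (1991).

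\bibitem{tshishiku} B.~Tshishiku, {\it Borel's stable range for the cohomology
of arithmetic groups}, J.~Lie Theory 29 (2019).

\bibitem{vermeire} P.~Vermeire, {\it Some results on secant varieties leading
to a geometric flip construction}, Compositio Math.\ 125 (2001).

\bibitem{voisin} C.~Voisin, {\it On the Chow ring of very general abelian
varieties and a question of Pirola}, arXiv:2607.07053.

\end{thebibliography}

\end{document}
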